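\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\At}{\mathrm{At}}
\newcommand{\at}{\mathrm{at}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\DRep}{\mathrm{DRep}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\bH}{\mathbf H}
\newcommand{\g}{\mathfrak g}

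\begin{document}

\title[Calabi--Yau algebras and the cohomology of moduli spaces]{Noncommutative Poisson Structures, Calabi--Yau Algebras and the Cohomology of Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

A Poisson structure on a smooth variety can be used to bracket functions, and it can be used to contract differential forms. On moduli spaces of representations, noncommutative Poisson geometry explains the first of these operations. Building on work of Kontsevich \cite{Ko} and Crawley-Boevey \cite{CB}, Berest, Chen, Eshmatov and Ramadoss introduced \emph{derived Poisson structures} on an algebra $A$. Such a structure gives a Lie bracket on the cyclic homology of $A$, which is related as follows to the homology $\mathrm H_\bullet(A,V)$ of the derived representation scheme $\DRep_V(A)$ of \cite{BKR}.

\begin{theorem}[\cite{BCER}, Theorem 2]\label{T0}
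A derived Poisson structure on $A$ induces a graded Poisson bracket on $\mathrm H_\bullet(A,V)^{\GL(V)}$ for which the trace map $\HC_\bullet(A)\to \mathrm H_\bullet(A,V)^{\GL(V)}$ is a homomorphism of Lie algebras.
\end{theorem}

The examples in \cite{BCER} come from Calabi--Yau algebras, the basic one being $k[x,y]$. It is now known in great generality that Calabi--Yau structures induce shifted Poisson structures on moduli of modules (see \cite{CEEY,Y,BD,BR}). These moduli spaces include projective varieties, such as the moduli of stable sheaves on a K3 surface. On a projective variety $M$, functions see only the small ring $H^\bullet(M,\cO_M)$, even when they are derived. We show in this paper that the noncommutative structure acts on the whole Hodge cohomology, through an infinite-dimensional algebra of operators. For projective moduli spaces in Calabi--Yau dimension two, this action determines the cohomology ring.

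Let $k=\mathbb C$, and let $A$ be a homologically smooth DG algebra which is Calabi--Yau of even dimension $d$. We do not assume that $A$ is proper. Write $Z=\HH^\bullet(A)$ for its Hochschild cohomology. From the Lie algebra $\HC_0(k[x,y])=k[x,y]$ of \cite[Section 5.4]{BCER} we form the current algebra
$$
\g_A=Z\otimes k[x,y],\qquad [\gamma\otimes f,\gamma'\otimes g]=\gamma\gamma'\otimes(f_yg_x-f_xg_y).
$$
By a \emph{moduli stack of $A$-modules} we mean a derived Artin stack $X$ with a family $E$ of $A$-modules, perfect over $\cO_X$, whose Atiyah class $\mathbb T_X[-1]\to\RHom_A(E,E)$ is an isomorphism. Open substacks of the moduli stacks of \cite{TV} are examples (see \cite[Section 3]{BD}), among them $[\DRep_V(A)/\GL(V)]$. The Hodge cohomology $\bH(X)=\bigoplus_{p,q}H^q(X,\wedge^p\mathbb L_X)$ receives a trace map
$$
\Tr:\ \cF_A:=\Sym(Z\otimes k[x])\longrightarrow \bH(X),
$$
which substitutes the Atiyah class for $x$. Its image is the ring of tautological classes.

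\begin{theorem}\label{T1}
There is a filtered algebra $\cW_A$, generated by elements $D_f(\gamma)$ with $\gamma\in Z$ and $f\in k[x,y]$, which has the following properties.

$(a)$ The Poisson algebra $\mathrm{gr}\,\cW_A$ is isomorphic to $\Sym(\g_A)$.

$(b)$ $\cW_A$ acts on $\bH(X)$ for every moduli stack $X$ of $A$-modules. The operator $D_{x^ay^b}(\gamma)$ is induced by morphisms
$$
\wedge^p\mathbb L_X\longrightarrow\wedge^{p+a-b}\mathbb L_X\,[\,|\gamma|+a-b+(b-1)d\,]
$$
in the derived category of $X$.

$(c)$ $\cW_A$ acts faithfully on $\cF_A$ by explicit differential operators, and $\Tr$ is a map of $\cW_A$-modules. In particular, the relations among tautological classes form a $\cW_A$-submodule of $\cF_A$.
\end{theorem}

The operators $D_1(\gamma)$ multiply by characters. The lowest relation in $\cW_A$ is $[D_y(\gamma),D_x(\gamma')]=D_1(\gamma\gamma')$. It says that the Poisson pairing of two tautological one-forms is the character of a cup product, which is the mechanism behind Theorem~\ref{T0} for Calabi--Yau algebras. Theorem~\ref{T1} extends this relation to forms of all degrees.

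Now let $d=2$. A \emph{moduli space of simple $A$-modules} is a smooth connected variety $M$ with a family $E$ such that, at each point $m$, one has $\Ext^{<0}(E_m,E_m)=0$ and $\End(E_m)=k$, and the Kodaira--Spencer map $T_mM\to\Ext^1(E_m,E_m)$ is bijective. Such a variety has a nondegenerate two-form $\sigma$. Let $\Lambda$ be contraction with the inverse bivector. In Section~\ref{S5} we attach three things to an element $F\in\cF_A$: a normalized tautological class $F_M\in\bH(M)$, an explicit centred version $F^c\in\cF_A$, and a Gaussian average $\langle F\rangle\in\Sym(Z)$. The last is the sum over ribbon graphs of the Hermitian one-matrix model, with weights taken from $Z$.

\begin{theorem}\label{T2}
Let $d=2$, and let $M$ be a moduli space of simple $A$-modules of dimension $2n\ge4$.

$(a)$ $\cW_A$ acts on the polynomial ring $\bH(M)[u,\varepsilon]$, the trace map to this ring is $\cW_A$-linear, and
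$$
\tfrac12D_{x^2}(1)=\sigma+u\varepsilon,\qquad \tfrac12D_{y^2}(1)=\Lambda+\partial_u\partial_\varepsilon .
$$

$(b)$ Suppose that $M$ is proper, and put $\lambda(F)=\frac1{n!}\int_M(-\sigma)^nF_M$. For every $F\in\cF_A$ of degree $2n$ in $x$,
$$
\int_MF_M=\lambda(\langle F^c\rangle).
$$

$(c)$ Suppose that $M$ is projective and that $\Ext^{\le0}(E_m,E_{m'})=0$ for $m\ne m'$. Then the trace map induces an isomorphism of rings and of $\cW_A$-modules
$$
\cF_A/J\ \cong\ H^\bullet(M,\mathbb C)[u,\varepsilon],
$$
where $J$ is the largest $\cW_A$-submodule of $\cF_A$ on which $\lambda$ vanishes.
\end{theorem}

The functional $\lambda$ is zero in positive degree in $x$, so it involves only the characters $Z\to H^\bullet(M,\cO_M)$. Thus $\cW_A$ and these characters determine all of $H^\bullet(M,\mathbb C)$.

The closest earlier results concern sheaves on surfaces. Hausel, Mellit, Minets and Schiffmann \cite{HMMS} constructed an action of the Hamiltonian vector fields of the plane on the cohomology of moduli of one-dimensional sheaves, on their way to the $P=W$ conjecture (see also \cite{DHKSV}). Their operators come from Hecke modifications at points of the surface. Ours are local on the moduli space, and they require no surface. For hyperk\"ahler manifolds, cup products with classes of degree two and their Lefschetz duals generate the finite-dimensional Lie algebra of Looijenga--Lunts and Verbitsky \cite{LL,V}. Oberdieck \cite{O1} expressed it in Nakajima operators for Hilbert schemes of K3 surfaces. The cohomology rings of those Hilbert schemes were computed by Lehn and Sorger \cite{LS}, and integrals over other moduli of sheaves on a K3 surface reduce to them by Markman's monodromy operators \cite{Ma2,O2}. Our proofs use neither Hilbert schemes nor monodromy. They also give Virasoro constraints indexed by $Z$ for every proper $M$ as above (Corollary~\ref{C2}). Constraints for such reduced fundamental classes were asked for in \cite[Section 1.8]{BLM}, and Wang \cite{W} found constraints for K3 surfaces.

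The combinatorial part of the construction is a version, with coefficients in $Z$, of the quantized necklace algebra of Schedler and Ginzburg \cite{Sch,GS}. For $Z=k$ its reduction is an algebra of the kind studied in \cite{EKR}. The geometric part combines the Cardy condition \cite{CW,PV} with Kapranov's interpretation of the Atiyah class as a Lie algebra action \cite{Ka}.

The paper is organized as follows. Section~\ref{S2} collects what we need about families of modules over a Calabi--Yau algebra. In Section~\ref{S3} we construct $\cW_A$ and compute its associated graded algebra. In Section~\ref{S4} we construct the action and prove Theorem~\ref{T1}. Section~\ref{S5} contains the proof of Theorem~\ref{T2}, the Virasoro constraints and an example.

\section{Calabi--Yau algebras and families of modules}\label{S2}

\subsection{Conventions}
Gradings are cohomological and all functors are derived. The homotopy category of perfect complexes on a derived stack $X$ is a rigid, idempotent complete, symmetric monoidal $k$-linear category. We allow morphisms of any degree. We write identities between morphisms using elements, as if all elements were even. The symmetry of the category supplies the Koszul signs. Shifts by multiples of $d$ contribute no signs, because $d$ is even.

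Put $A^e=A\otimes A^{\rm op}$ and $A^!=\RHom_{A^e}(A,A^e)$. Our assumption is that $A$ is a perfect $A^e$-module and that an isomorphism of bimodules $A^!\cong A[-d]$ is given. It corresponds to a class $\omega\in\HH_d(A)$. For every bimodule $N$, cap product with $\omega$ is an isomorphism
\begin{equation}\label{vdb}
\RHom_{A^e}(A,N)\ \cong\ A\otimes_{A^e}N\,[-d].
\end{equation}
In particular it identifies $Z$ with $\HH_\bullet(A)$.

A \emph{family} on $X$ is an $A\otimes\cO_X$-module $E$ which is perfect over $\cO_X$. Since $A$ is smooth,
$$
\cH:=\RHom_A(E,E)=\RHom_{A^e}(A,E\otimes E^\vee)
$$
is a perfect complex on $X$. It is an algebra under composition.

\subsection{Characters}
Let $B$ be an algebra over $\cO_X$, and let $N$ be a $B$-module which is perfect over $\cO_X$. The functor $-\otimes_BN$ induces the \emph{character} $\chi_N:\HH(B)\to\cO_X$ on the Hochschild complex relative to $X$. Its composite with $B\to\HH(B)$ is the trace of the action. We use the following standard consequences of the functoriality and multiplicativity of Hochschild homology (see \cite{Sh,PV}, and \cite{HSS} for the formalism over a base).
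\begin{itemize}
\item[(i)] $\chi_{N\otimes N'}=\chi_N\otimes\chi_{N'}$, and $\chi_{N^\vee}=\chi_N$ under $\HH(B^{\rm op})=\HH(B)$.
\item[(ii)] If $B$ is a DG algebra over $k$, $P$ is a perfect right $B$-module and $N$ is a $B\otimes B'$-module, then $\chi_{P\otimes_BN}=\chi_N(\ch(P)\otimes-)$.
\end{itemize}

A family $E$ is a module over $A\otimes\cH$. For $\alpha\in\HH_\bullet(A)$ and $h\in\cH$ one has $\chi_E(\alpha\otimes h)=\tr(\alpha\cap h)$, where $\tr:A\otimes_{A^e}(E\otimes E^\vee)\to\cO_X$ is the evaluation map. Indeed, both sides describe the map induced on Hochschild homology by the functor $-\otimes_AE$ together with its endomorphism $h$. Define
$$
t:\cH\to\cO_X[-d],\qquad t(h)=\chi_E(\omega\otimes h).
$$
Each $\gamma\in Z$ acts on $E$ and so gives a section of $\cH$, again written $\gamma$. This assignment is multiplicative. We call a section $z$ of $\cH$ \emph{central} if the morphism $[z,-]$ is zero.

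\begin{proposition}\label{P1}
There is an element $C=\sum_\nu\gamma_\nu\otimes\gamma^\nu\in Z\otimes Z$ of degree $2d$ which is symmetric and satisfies
\begin{equation}\label{bal}
(\gamma\otimes1)\,C=(1\otimes\gamma)\,C\qquad(\gamma\in Z),
\end{equation}
such that the following hold for every family.

$(a)$ The pairing $t(ab)$ on $\cH$ is symmetric and perfect.

$(b)$ The sections $\gamma\in Z$ are central.

$(c)$ The trace of $h\mapsto ahb$ on $\cH$ equals $\sum_\nu t(\gamma_\nu a)\,t(\gamma^\nu b)$, as morphisms $\cH\otimes\cH\to\cO_X$.
\end{proposition}

\begin{proof}
The pairing is symmetric because $t$ factors through $\HH(\cH)$. Associativity of the cap product gives $t(ab)=\tr((\omega\cap a)\cap b)$. The bimodule $N=E\otimes E^\vee$ is self-dual under the trace form, so $(c,b)\mapsto\tr(c\cap b)$ is the perfect pairing between $A\otimes_{A^e}N$ and $\RHom_{A^e}(A,N)$. Together with \eqref{vdb} this proves $(a)$.

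A class $\gamma$ is an $\cO_X$-linear natural transformation of the identity functor on $A\otimes\cO_X$-modules. It therefore commutes with the evaluation morphism $\cH\otimes E\to E$. This is $(b)$.

Define $C$ by
$$
\ch(A^!)=\sum\nolimits_\nu(\omega\cap\gamma_\nu)\otimes(\omega\cap\gamma^\nu)\ \in\ \HH_\bullet(A^e)=\HH_\bullet(A)\otimes\HH_\bullet(A).
$$
As an $\cH$-bimodule, $\cH$ is $A^!\otimes_{A^e}(E\otimes E^\vee)$. By (i) and (ii), the trace in $(c)$ is $\sum_\nu\chi_E((\omega\cap\gamma_\nu)\otimes a)\,\chi_E((\omega\cap\gamma^\nu)\otimes b)$. Since $\chi_E((\omega\cap\gamma)\otimes a)=\tr(\omega\cap\gamma a)=t(\gamma a)$, this proves $(c)$.

The flip $A^e\cong(A^e)^{\rm op}$ induces the transposition of $\HH_\bullet(A)^{\otimes2}$. It takes the right module $A$ to the left module $A$, whose class is that of its dual right module $A^!$. So the transpose of $\ch(A)$ is $\ch(A^!)=(-1)^d\ch(A)=\ch(A)$, and $C$ is symmetric. Finally, for $\zeta\in\HH^\bullet(A^e)$, the class $\ch(A)\cap\zeta$ is the Hochschild class of the endomorphism that $\zeta$ induces on the bimodule $A$. Both $\gamma\otimes1$ and $1\otimes\gamma$ induce $\gamma$, which gives \eqref{bal}.
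\end{proof}

Let $\kappa=\sum_ie_i\otimes e^i:\cO_X\to\cH\otimes\cH[d]$ be the copairing inverse to $t(ab)$. Proposition~\ref{P1} gives
\begin{equation}\label{cj}
\sum_it(e_ia)\,t(e^ib)=t(ab),\qquad \sum_it(e_i\,a\,e^i\,b)=\sum_\nu t(\gamma_\nu a)\,t(\gamma^\nu b).
\end{equation}

\subsection{Atiyah classes}
Assume that $X$ has a perfect tangent complex. Every perfect complex $N$ has an Atiyah class $\at_N:\mathbb T_X[-1]\otimes N\to N$. It is natural in $N$, satisfies the Leibniz rule for tensor products, and vanishes for $N=\cO_X$. The same holds $A$-linearly for families (see \cite{Ka} and \cite[Section 3]{BD}). Thus $\at_E$ gives a morphism $\At:\mathbb T_X[-1]\to\cH$.

Call a family \emph{complete} if there are finitely many central sections $z_j:\cO_X[-n_j]\to\cH$ such that
$$
(\At,z_j):\ \mathbb T_X[-1]\oplus\bigoplus\nolimits_j\cO_X[-n_j]\longrightarrow\cH
$$
has a right inverse. Put $\cS=\bigoplus_p\Sym^p(\cH^\vee)$, and write $H^\bullet(X,\cS)$ for the direct sum of the cohomologies of the summands. The commutator of $\cH$ induces an action by derivations $\ad:\cH\otimes\cS\to\cS$.

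\begin{lemma}\label{L1}
If the family is complete, then for every $s\in H^\bullet(X,\cS)$ the morphism $\cH\to\cS$ given by $h\mapsto\ad(h\otimes s)$ is zero.
\end{lemma}

\begin{proof}
Apply naturality and the Leibniz rule to the evaluation morphism $\cH\otimes E\to E$. By adjunction, we get $\at_\cH(\xi\otimes h)=[\At(\xi),h]$. Passing to duals and symmetric powers gives $\at_\cS=\ad\circ(\At\otimes1)$. The class $s$ is a morphism from $\cO_X$ to a shift of $\cS$, and $\at_{\cO_X}=0$. Hence $\at_\cS\circ(1\otimes s)=0$, that is, the morphism in the lemma vanishes after composition with $\At$. It also vanishes after composition with any central section. By completeness it is zero.
\end{proof}

\section{The algebra $\cW_A$}\label{S3}

This section uses only the graded commutative algebra $Z$ and the element $C$.

\subsection{Contractions}
Given an alphabet, consider the graded symmetric algebra on $Z\otimes(\text{span of cyclic words})$. The letters are even, and the empty word $\varnothing$ is allowed. We write $(\gamma;U)$ for the generator with label $\gamma$ and cyclic word $U$.

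Let $i$ and $j$ be two occurrences of letters in a monomial. The \emph{contraction} $c_{ij}$ removes them by one of the rules
\begin{equation}\label{rules}
(\gamma;iU)\,(\gamma';jV)\mapsto(\gamma\gamma';UV),\qquad
(\gamma;iUjV)\mapsto\sum_\nu(\gamma\gamma_\nu;U)\,(\gamma^\nu;V),
\end{equation}
and leaves the other factors unchanged. We have $c_{ij}=c_{ji}$ by \eqref{bal} and the symmetry of $C$.

Put $e=\sum_\nu\gamma_\nu\gamma^\nu\in Z$. For $b\ge1$ put
$$
\delta_b(\gamma)=(\gamma\otimes1\otimes\cdots\otimes1)\,C_{12}C_{23}\cdots C_{b-1,b}\in Z^{\otimes b}.
$$
By \eqref{bal}, $C_{12}C_{23}=C_{12}C_{13}$. It follows that the product of the $C_{ij}$ over the edges of any tree on $\{1,\dots,b\}$ is the same, and that $\gamma$ may be placed in any tensor factor. In particular $\delta_b(\gamma)$ is symmetric.

Suppose we are given a monomial $\prod_v(\gamma_v;U_v)$ and a set $\mathfrak m$ of disjoint pairs of occurrences. Take an oriented disc for each $v$, with $U_v$ written around its boundary. For each pair in $\mathfrak m$ attach a band, compatibly with the orientations. Consider a component of the resulting surface. If it has genus $g$, and the remaining letters spell $V_1,\dots,V_b$ on its boundary circles, give it the weight
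\begin{equation}\label{weight}
\sum(\beta_1;V_1)\cdots(\beta_b;V_b),\qquad\text{where}\quad \sum\beta_1\otimes\cdots\otimes\beta_b=\delta_b\Big(e^g\prod\gamma_v\Big).
\end{equation}
The last product is over the discs in that component.

\begin{lemma}\label{L2}
Contracting the pairs of $\mathfrak m$ in any order gives the product of the weights \eqref{weight}. In particular, contractions along disjoint pairs commute.
\end{lemma}

\begin{proof}
We attach the bands one at a time. There are three cases.

If both ends of the new band lie on one boundary circle, then $g$ is unchanged and $b$ increases by one. The contraction applies $\delta_2$ to one factor of $\delta_b(\gamma)$, which gives $\delta_{b+1}(\gamma)$.

If the ends lie on different circles of one component, then $g$ increases by one and $b$ decreases by one. The contraction multiplies two factors of $\delta_b(\gamma)$, which gives $\delta_{b-1}(e\gamma)$.

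If the ends lie on different components, the genera add. The contraction multiplies one factor of $\delta_b(\gamma)$ by one factor of $\delta_{b'}(\gamma')$, which gives $\delta_{b+b'-1}(\gamma\gamma')$.
\end{proof}

We write $c_{\mathfrak m}$ for the composite of these contractions.

\subsection{Definitions}
Take the alphabet $\{x,y\}$, and let
$$
\cN_A=\Sym\big(Z\otimes k\langle x,y\rangle_\natural\big),
$$
where $\natural$ denotes the quotient by the span of commutators. For monomials $F$ and $G$ put
$$
F*G=\sum_{\mathfrak m}c_{\mathfrak m}(FG).
$$
Here $\mathfrak m$ runs over all partial matchings, including the empty one, between occurrences of $y$ in $F$ and occurrences of $x$ in $G$. By Lemma~\ref{L2}, both $(F*G)*H$ and $F*(G*H)$ are the sum over all matchings in which each pair consists of a $y$ and an $x$ from a later factor. So $*$ is associative.

The monomials that contain a $y$ span a left ideal, with quotient $\cF_A$. Hence $\cF_A$ is a left $\cN_A$-module: a monomial $F$ acts on $f$ by contracting all its letters $y$ with letters of $f$, in all possible ways. We define $\cW_A$ to be the image of $\cN_A$ in $\End(\cF_A)$. We let $D_{x^ay^b}(\gamma)$ be the image of $(\gamma;x^ay^b)$, and extend $D_f(\gamma)$ linearly in $f$. The degree in $y$ filters $\cN_A$, and therefore also $\cW_A$.

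For example, put $p_m(\gamma)=(\gamma;x^m)$. Then $D_{x^m}(\gamma)$ is multiplication by $p_m(\gamma)$, and $D_y(1)$ is the derivation $p_m(\gamma)\mapsto m\,p_{m-1}(\gamma)$. The operator $\Delta:=\frac12D_{y^2}(1)$ is the sum of the $c_{ij}$ over all unordered pairs of occurrences. It is the second order operator with $\Delta(1)=0$ and
\begin{equation}\label{lap}
\begin{gathered}
\Delta\,p_m(\gamma)=\frac m2\sum_{i+j=m-2}\ \sum_\nu p_i(\gamma\gamma_\nu)\,p_j(\gamma^\nu),\\
\big[[\Delta,p_l(\gamma)],\,p_m(\gamma')\big]=lm\;p_{l+m-2}(\gamma\gamma').
\end{gathered}
\end{equation}

To describe the kernel of $\cN_A\to\cW_A$, adjoin two letters $h,h'$ which take no part in the matchings that define $*$. For a word $w$ in $x$ and $y$, set
\begin{equation}\label{mu}
\mu(\gamma,w)=c_{h'h}\big((\gamma;h'w)*(1;h[x,y])\big)\in\cN_A .
\end{equation}
By Lemma~\ref{L2} we may contract $h'$ with $h$ first. This gives
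\begin{multline}\label{mu2}
\mu(\gamma,w)=(\gamma;w[x,y])\\
+\sum_{w=w'yw''}\sum_\nu\Big((\gamma\gamma_\nu;w'')(\gamma^\nu;yw')-(\gamma\gamma_\nu;w''y)(\gamma^\nu;w')\Big).
\end{multline}

\subsection{The structure of $\cW_A$}

\begin{theorem}\label{T3}
The kernel of $\cN_A\to\cW_A$ is the left ideal $I$ generated by the elements $\mu(\gamma,w)$. The map $\gamma\otimes f\mapsto D_f(\gamma)$ induces an isomorphism of Poisson algebras $\Sym(\g_A)\cong\mathrm{gr}\,\cW_A$.
\end{theorem}

\begin{proof}
Let $\cN'\subset\cN_A$ consist of the polynomials, for the commutative product, in the elements $(\gamma;x^ay^b)$. Thus $\cN'\cong\Sym(\g_A)$.

{\bf Step 1.} \emph{The ideal $I$ acts by zero on $\cF_A$.} The element $(1;h[x,y])$ acts on a monomial by replacing one letter $x$ by $hx-xh$, summed over all occurrences. Within a factor $(\gamma;x^m)$ these terms add up to $(\gamma;hx^m-x^mh)=0$. So this element annihilates $\cF_A$. By associativity and Lemma~\ref{L2}, so does \eqref{mu}.

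{\bf Step 2.} \emph{Every element of $\cN_A$ is congruent modulo $I$ to an element of $\cN'$ of no larger degree in $y$.} Two cyclic words with the same numbers of letters $x$ and $y$ differ by a linear combination of words $w[x,y]$. By \eqref{mu2}, for any monomial $G$ the difference
$$
G\cdot(\gamma;w[x,y])-G*\mu(\gamma,w)
$$
has smaller degree in $y$ than its first term. The claim follows by induction on this degree.

{\bf Step 3.} \emph{No nonzero $G\in\cN'$ acts by zero on $\cF_A$.} Let $G_B\ne0$ be the component of $G$ of top degree $B$ in $y$, and let $f=p_{N+1}(1)/(N+1)$. The commutator $G*f-f*G$ is the sum over nonempty matchings. Those with one pair replace a letter $y$ by $x^N$. The others lower the degree in $y$ by at least two. Hence the $B$-fold commutator of $G$ with $f$ is
$$
B!\;G_B|_{y=x^N}\ \in\ \cF_A .
$$
The substitution sends $(\gamma;x^ay^b)$ to $p_{a+Nb}(\gamma)$. For large $N$ the numbers $a+Nb$ are distinct for the finitely many pairs $(a,b)$ that occur in $G_B$. So this element is nonzero, and it acts nontrivially on $1\in\cF_A$. If $G$ acted by zero, all its commutators would too.

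Steps 1--3 show that $\cN_A=\cN'\oplus I$, that $I$ is the kernel, and that $\mathrm{gr}\,\cW_A\cong\cN'$ as algebras. The leading term of the commutator of $(\gamma;U)$ and $(\gamma';V)$ is a sum of single contractions of the first type in \eqref{rules}. A $y$ of $U$ and an $x$ of $V$ are removed with a plus sign, and an $x$ of $U$ and a $y$ of $V$ with a minus sign. In $\mathrm{gr}\,\cW_A$ the order of the letters is immaterial, so this is the bracket of $\g_A$.
\end{proof}

\section{The action on Hodge cohomology}\label{S4}

\subsection{The main theorem}
We prove the following more precise form of Theorem~\ref{T1}.

\begin{theorem}\label{T4}
Let $E$ be a family of $A$-modules on $X$.

$(a)$ The algebra $\cN_A$ acts on the complex $\cS$ by morphisms in the derived category of $X$. The map $\Tr:\cF_A\to H^\bullet(X,\cS)$, $f\mapsto f\cdot1$, is a homomorphism of rings and of $\cN_A$-modules.

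$(b)$ If $E$ is complete, the action on $H^\bullet(X,\cS)$ factors through $\cW_A$.
\end{theorem}

\subsection{Proof of Theorem~\ref{T4}}
A monomial $F$ whose letters are numbered $1,\dots,r$ defines a morphism $\hat F:\cH^{\otimes r}\to\cO_X$. It is the product, over the factors $(\gamma;i_1\cdots i_m)$ of $F$, of the morphisms $t(\gamma\,h_{i_1}\cdots h_{i_m})$. This is well defined on cyclic words, since $t$ is symmetric and $\gamma$ is central. Comparing \eqref{cj} with \eqref{rules} and using centrality again, we find that
\begin{equation}\label{ev}
\widehat{c_{ij}F}\ \text{ is obtained from $\hat F$ by inserting $\kappa$ in the places $i$ and $j$.}
\end{equation}

Regard $\cS$ as the algebra of polynomial functions of a variable $x\in\cH$. It carries the multiplication $\cH^\vee\otimes\cS\to\cS$ and the directional derivative $\partial:\cH\otimes\cS\to\cS$. As in any $\mathbb Q$-linear tensor category, these satisfy the canonical commutation relations. For a monomial $F$ with $a$ letters $x$ and $b$ letters $y$, define the normally ordered operator
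$$
\Op(F)=\sum\hat F(x,\dots,x;\,e_{i_1},\dots,e_{i_b})\ \partial_{e^{i_1}}\cdots\partial_{e^{i_b}} .
$$
Thus one copy of $\kappa$ is used for each letter $y$. The result maps $\Sym^p\cH^\vee$ to a shift of $\Sym^{p+a-b}\cH^\vee$.

To bring $\Op(F)\Op(G)$ into normal order, move the derivatives of $\Op(F)$ past the variables of $\Op(G)$. The commutation relations produce one term for each partial matching between the letters $y$ of $F$ and the letters $x$ of $G$. In that term, each matched pair of places receives a copy of $\kappa$. By \eqref{ev},
$$
\Op(F)\Op(G)=\Op(F*G).
$$
For $f\in\cF_A$ the operator $\Op(f)$ is a multiplication, and operators containing a $y$ annihilate $1$. This proves $(a)$.

The same construction applies to monomials that also contain $h$ or $h'$ once, the extra letter being an additional argument in $\cH$. The element $(\gamma;h'w)$ gives a morphism $P:\cH\otimes\cS\to\cS$. Since $t(h[x,y])=t([h,x]y)$, the element $(1;h[x,y])$ gives the derivative along the vector field $x\mapsto[h,x]$, which is $-\ad$. By \eqref{mu} and \eqref{ev}, $-\Op(\mu(\gamma,w))$ is the composite
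$$
\cS\xrightarrow{\ \kappa\otimes1\ }\cH\otimes\cH\otimes\cS\xrightarrow{\ 1\otimes\ad\ }\cH\otimes\cS\xrightarrow{\ P\ }\cS .
$$
If $E$ is complete, Lemma~\ref{L1} shows that this composite annihilates every class in $H^\bullet(X,\cS)$. So the left ideal $I$ acts by zero, and $(b)$ follows from Theorem~\ref{T3}. \qed

\subsection{Proof of Theorem~\ref{T1}}
Part $(a)$ is Theorem~\ref{T3}, and $\cW_A$ acts faithfully on $\cF_A$ by definition. On a moduli stack, $\At$ is an isomorphism. So the family is complete, $\Sym^p\cH^\vee=\wedge^p\mathbb L_X[p]$, and $H^\bullet(X,\cS)=\bH(X)$. Parts $(b)$ and $(c)$ now follow from Theorem~\ref{T4}. For the shift in $(b)$, note that $t$ has degree $-d$ and $\kappa$ has degree $d$, so $\Op(\gamma;x^ay^b)$ has degree $|\gamma|+(b-1)d$ on $\cS$. \qed

\section{Moduli spaces from $2$-Calabi--Yau algebras}\label{S5}

In this section $d=2$, and $M$ is a moduli space of simple $A$-modules of dimension $2n\ge4$. Put $\chi=2-2n$ and $\Omega^\bullet=\bigoplus_p\Omega_M^p[p]$.

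\subsection{The action on $\bH(M)$}
Consider the central section $w=\sum_\nu t(\gamma_\nu)\gamma^\nu$ of $\cH$. It has degree two. By Proposition~\ref{P1}$(c)$, $t(w)$ is the rank of $\cH$, which is $\chi\ne0$. Therefore
$$
(1,\At,w):\ \cO_M\oplus T_M[-1]\oplus\cO_M[-2]\longrightarrow\cH
$$
is an isomorphism on every fibre, and hence an isomorphism. In particular the family is complete.

We have $t(1)=0$ and $t(\At)=0$, since these lie in $H^{-2}(\cO_M)$ and $H^{-1}(\Omega^1_M)$. Put
$$
\theta=\frac{t(w\,\At)}{\chi}\in H^1(\Omega_M^1),\qquad\varphi=\At-\theta\cdot1,\qquad \pi=\frac w\chi-\frac{t(w^2)}{2\chi^2}\cdot1 .
$$
The section $\pi$ is central, and
$$
t(\pi)=1,\qquad t(\pi^2)=0,\qquad t(\varphi)=t(\pi\varphi)=0 .
$$
So $\cH$ is the orthogonal sum of $\varphi(T_M[-1])$ and the hyperbolic plane spanned by $1$ and $\pi$. It follows that $\sigma:=\frac12t(\varphi^2)$ is a nondegenerate two-form. For sheaves on a surface it is Mukai's form, up to a scalar. Let $\Lambda$ be one half of the Laplacian on $\Omega^\bullet$ defined by the inverse form. Since $T_M[-1]$ has rank $-2n$, we have
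\begin{equation}\label{sl2}
[\Lambda,\sigma]=p-n\qquad\text{on }\Omega_M^p .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T2}$(a)$]
Write $x=\varphi+u\cdot1+\varepsilon\pi$. This identifies $\cS$ with $\Omega^\bullet[u,\varepsilon]$, and Theorem~\ref{T4} gives the action and the linearity of $\Tr$. The quadratic form $\frac12t(x^2)$ equals $\sigma+u\varepsilon$. The operator $\frac12D_{y^2}(1)$ is one half of the corresponding Laplacian, which is $\Lambda+\partial_u\partial_\varepsilon$.
\end{proof}

The variables $u$ and $\varepsilon$ can be split off. In the notation of Section~\ref{S4},
$$
\varepsilon=t(x),\qquad u=t(\pi x),\qquad\partial_u=t(y),\qquad\partial_\varepsilon=t(\pi y).
$$
The section $\pi$ is a combination of elements of $Z$ whose coefficients are polynomials in the characters $t(\gamma)$. So these four operators lie in the image of $\cW_A$, where they generate a Weyl algebra $\mathcal A_2$. Each $\Op(F)$ is a polynomial in them with coefficients acting on $\bH(M)$, and the coefficients can be extracted by taking commutators. Hence the image of $\cW_A$ has the form
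\begin{equation}\label{split}
\cW_M\otimes\mathcal A_2,\qquad\cW_M\subset\End\,\bH(M).
\end{equation}

For a central section $z$ put $\tau_m(z)=t(z\varphi^m)$. For $F\in\cF_A$ put $F_M=\Tr(F)|_{u=\varepsilon=0}$, so that $p_m(\gamma)_M=\tau_m(\gamma)$. The classes $F_M$ form the \emph{tautological ring} $R\subset\bH(M)$. The algebra $\cW_M$ contains $\Lambda$ and all multiplications by elements of $R$. By \eqref{split}, every $\cW_A$-submodule of $\bH(M)[u,\varepsilon]$ has the form $K[u,\varepsilon]$ with $K$ stable under $\cW_M$. In particular,
\begin{equation}\label{im}
\Tr(\cF_A)=R[u,\varepsilon].
\end{equation}

\begin{corollary}\label{C1}
Whether or not $M$ is proper, $R$ is stable under $\cW_M$. In particular it is stable under $\Lambda$, and $\sigma^j:R^{n-j,q}\to R^{n+j,q}$ is an isomorphism for all $j\ge0$ and all $q$.
\end{corollary}

\begin{proof}
The first statement follows from \eqref{im}. We have $\sigma=\frac12\tau_2(1)\in R$. So \eqref{sl2} makes $R$ an $\mathfrak{sl}_2$-module with bounded weights, which gives the last statement.
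\end{proof}

\subsection{Gaussian averages}
For $F\in\cF_A$ of degree $2m$ in $x$, define
$$
\langle F\rangle=\frac{\Delta^mF}{m!}=\sum_{\mathfrak m}c_{\mathfrak m}(F)\ \in\ \Sym(Z),
$$
where $\mathfrak m$ runs over the perfect matchings of the letters of $F$. By Lemma~\ref{L2}, this is the ribbon graph expansion of the one-matrix model \cite{BIZ}. A connected graph of genus $g$ with $b$ faces and vertex labels $\gamma_v$ has weight $\delta_b(e^g\prod\gamma_v)$.

Write $\partial=D_y(1)$ and $\vartheta=\chi^{-1}\sum_\nu p_0(\gamma_\nu)p_1(\gamma^\nu)$. The centred version of $F$ is
$$
F^c=\sum_{j\ge0}\frac{(-\vartheta)^j}{j!}\,\partial^jF .
$$
It has the same degree in $x$ as $F$, and $F^c=F$ if $\partial F=0$.

\begin{proposition}\label{P2}
Whether or not $M$ is proper, for every $F$ of degree $2m$ in $x$ one has $\frac1{m!}\Lambda^mF_M=\langle F^c\rangle_M$ in $H^\bullet(M,\cO_M)$.
\end{proposition}

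\begin{proof}
We have $\vartheta_M=t(w\varphi)/\chi=0$, so $(F^c)_M=F_M$. The element $\partial F^c$ is a multiple of $1-\partial\vartheta$, and $\Tr(\partial\vartheta)=t(w)/\chi=1$. Since $\partial$ acts as $\partial_u$, the class $\Tr(F^c)$ does not depend on $u$. By Theorem~\ref{T2}$(a)$,
$$
m!\,\Tr\langle F^c\rangle=(\Lambda+\partial_u\partial_\varepsilon)^m\,\Tr(F^c)=\Lambda^m\,\Tr(F^c).
$$
Now set $u=\varepsilon=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}$(b)$]
By \eqref{sl2}, $\Lambda\sigma^j=j(j-1-n)\sigma^{j-1}$. Hence $\Lambda^n\sigma^n=(-1)^n(n!)^2$. The form $\sigma^n$ trivializes $\Omega^{2n}_M$, and $\Lambda$ is $\cO_M$-linear. So every $\alpha\in H^\bullet(\Omega^{2n}_M)$ satisfies
\begin{equation}\label{top}
\alpha=\frac{(-\sigma)^n}{n!}\cdot\frac{\Lambda^n\alpha}{n!} .
\end{equation}
Take $\alpha=F_M$, apply Proposition~\ref{P2} and integrate.
\end{proof}

\subsection{The cohomology ring}
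We use the following computation of Markman \cite[Lemma 4]{Ma1}. Let $V_0\to V_1\to V_2$ be a complex of vector bundles on a smooth variety, with $V_1-V_0-V_2$ of rank $2n-2$. Suppose that the cokernels of the second map and of the transpose of the first are line bundles on a smooth subvariety $Y$ of codimension $2n$. Then
$$
c_{2n}(V_1-V_0-V_2)=[Y].
$$
The class $c_{2n-1}$ is zero, because it vanishes off $Y$. Step 1 below is Markman's argument for sheaves, with Proposition~\ref{P1}$(c)$ in place of the Riemann--Roch theorem.

\begin{proof}[Proof of Theorem~\ref{T2}$(c)$]
{\bf Step 1.} \emph{We have $R=\bH(M)$.} Let $E_1,E_2$ be the two pullbacks of $E$ to $M\times M$, and let $\Theta=\RHom_A(E_1,E_2)$. By hypothesis and by Proposition~\ref{P1}$(a)$ for $E_1\oplus E_2$, the fibres of $\Theta$ have cohomology in degrees $0,1,2$, and only in degree $1$ off the diagonal $Y$. So $\Theta$ is represented by a three-term complex of vector bundles, and $-\Theta$ has rank $2n-2$.

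Near a point $(m,m)$, $\Theta$ has a minimal model $\cO\to\cO^{2n}\to\cO$. Its differentials vanish on $Y$, since the fibre cohomology has constant dimension there. Their derivatives in a normal direction $\xi\in T_mM=\Ext^1(E_m,E_m)$ are, up to sign, the maps $\Ext^0\to\Ext^1$ and $\Ext^1\to\Ext^2$ of composition with $\xi$. Each of these maps determines $\xi$, the second by Proposition~\ref{P1}$(a)$. So the $2n$ entries of each differential generate the ideal of $Y$. Markman's computation gives $c_{2n}(-\Theta)=[Y]$ and $c_{2n-1}(-\Theta)=0$.

As in the proof of Lemma~\ref{L1}, the Atiyah class of $\Theta$ is $h\mapsto\At_2\,h-h\,\At_1$. The Chern character in Hodge cohomology is the trace of its exponential. Proposition~\ref{P1}$(c)$ for $E_1\oplus E_2$ therefore gives
$$
\ch(\Theta)=\exp(\theta_2-\theta_1)\sum_\nu t(\gamma_\nu\exp\varphi_2)\;t(\gamma^\nu\exp(-\varphi_1)).
$$
The sum lies in $R\otimes R$. For a class of rank $2n-2$, multiplying the Chern character by $\exp(\ell)$ changes $c_{2n}$ by $-\ell\,c_{2n-1}$, which is zero here. Hence $[Y]\in R\otimes R$. Since $[Y]$ acts on $\bH(M)$ as the identity correspondence, $R=\bH(M)$.

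{\bf Step 2.} By Step 1 and \eqref{im}, $\Tr$ maps $\cF_A$ onto $\bH(M)[u,\varepsilon]$. Its kernel is a submodule on which $\lambda$ vanishes, so it lies in $J$. Conversely, $\Tr(J)=K[u,\varepsilon]$, where $K$ is an ideal of $\bH(M)$ stable under $\Lambda$. If $K\ne0$, then by Serre duality $K$ contains a class $\alpha\in H^{2n}(\Omega_M^{2n})$ with $\int_M\alpha=1$. Then $\Lambda^n\alpha/n!=F_M$ for some $F\in J$, and \eqref{top} gives $\lambda(F)=1$. This is a contradiction, so $J=\ker\Tr$. Finally, $\bH(M)\cong H^\bullet(M,\mathbb C)$ as rings by Hodge theory.
\end{proof}

\subsection{Virasoro constraints}
The operators of order one give the following.

\begin{corollary}\label{C2}
For $\gamma\in Z$ and $r\ge0$ there is a derivation $R_r(\gamma)$ of $\bH(M)$ such that
$$
R_r(\gamma)\,\tau_m(\gamma')=m\big(\tau_{m+r}(\gamma\gamma')-\tau_{r+1}(\gamma\pi)\,\tau_{m-1}(\gamma')-\tau_{r+1}(\gamma)\,\tau_{m-1}(\pi\gamma')\big).
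$$
If $M$ is proper, then $\int_M\big(R_r(\gamma)\alpha+T_r(\gamma)\,\alpha\big)=0$ for all $\alpha\in\bH(M)$, where
$$
T_r(\gamma)=\sum_{i+j=r}\sum_\nu\tau_i(\gamma\gamma_\nu)\,\tau_j(\gamma^\nu)-2(r+1)\,\tau_r(\gamma\pi).
$$
\end{corollary}

\begin{proof}
The orthogonal projection of $\cH$ onto $T_M[-1]$ is $a\mapsto a-t(\pi a)\cdot1-t(a)\pi$. Let $\xi$ be the projection of $\gamma\varphi^{r+1}$, and let $R_r(\gamma)$ be the derivative along $\xi$ on $\Omega^\bullet$. The first formula follows.

The divergence of $\xi$ is the trace of $h\mapsto\sum_{i+j=r}\gamma\varphi^ih\varphi^j$ on the summand $T_M[-1]$. The trace on all of $\cH$ is given by Proposition~\ref{P1}$(c)$. The summands spanned by $1$ and by $\pi$ each contribute $(r+1)\tau_r(\gamma\pi)$. So the divergence is $T_r(\gamma)$. By the Leibniz rule, $R_r(\gamma)+T_r(\gamma)$ is the composite
$$
\Omega^\bullet\xrightarrow{\ \xi\ }T_M[-1]\otimes\Omega^\bullet\longrightarrow\Omega^\bullet,
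$$
where the second map is contraction. Its component with values in $\Omega_M^{2n}$ factors through $T_M\otimes\Omega^{2n+1}_M=0$.
\end{proof}

\subsection{K3 and abelian surfaces}
The derived category of a projective K3 or abelian surface is that of a smooth and proper $2$-Calabi--Yau DG algebra. All of Theorem~\ref{T2} applies to its fine projective moduli spaces of stable sheaves of dimension at least four. Here $C$ is nondegenerate \cite{Sh}, so $Z$ is a Frobenius algebra in degrees $0,\dots,4$. Let $\int_Z$ be its counit, and let $\pt\in Z^4$ satisfy $\int_Z\pt=1$. For an abelian surface $e=0$, so only planar graphs contribute to $\langle F\rangle$. For a K3 surface $e=24\,\pt$, so only components of genus zero and one contribute.

As a check, we compute some known numbers in the K3 case. Write $hh'=(h,h')\,\pt$ for $h,h'\in Z^2$. Put $\eta=t(\pt)\in H^2(\cO_M)$, and define $v\in Z^2$ by $t(h)=(h,v)$. Then $w=\eta+v$ and $(v,v)=\chi$. The value on $M$ of a connected graph is $\int_Ze^gw^b\prod\gamma_i$, where the $\gamma_i$ are its vertex labels.

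Let $\ell=p_1(h)$ with $(h,v)=0$. By Proposition~\ref{P1}$(c)$, the class $c_2(M)=\ch_2(\cH)$ is $Q_M$, where
$$
Q=\sum\nolimits_\nu\big(p_2(\gamma_\nu)\,p_0(\gamma^\nu)-p_1(\gamma_\nu)\,p_1(\gamma^\nu)\big).
$$
Both $\ell$ and $Q$ are annihilated by $\partial$. We find
$$
\langle\ell^2\rangle_M=(h,h)\,\eta,\qquad\langle Q\rangle_M=\int_Z(w^3-ew)=-6(n+3)\,\eta .
$$
The matchings that join $Q$ to two copies of $\ell$ contribute zero, by \eqref{bal}. Those that join two copies of $Q$ to each other contribute $2\int_Z(w^4-ew^2)=-24(n+1)\eta^2$. For $n=2$, with $q=-(h,h)$ and $\lambda_0=\frac12\int_M\sigma^2\eta^2$, Theorem~\ref{T2}$(b)$ gives
$$
\int_M\ell_M^4=3q^2\lambda_0,\qquad\int_Mc_2\,\ell_M^2=30\,q\,\lambda_0,\qquad\int_Mc_2^2=(900-72)\,\lambda_0=828\,\lambda_0 .
$$
With $\lambda_0=1$ these are the familiar numbers of the Hilbert square of a K3 surface.

\subsection{Remarks}
The proofs of parts $(a)$ and $(b)$ of Theorem~\ref{T2} and of both corollaries work without change for smooth Deligne--Mumford stacks. They therefore cover moduli spaces that have only a twisted universal family, by passing to a $\mu_r$-gerbe.

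Suppose that $M$ in Theorem~\ref{T2}$(c)$ is irreducible symplectic. Then $\cW_M$ contains $\Lambda$ and all cup products. The Lie algebra of \cite{LL,V} is generated by the cup products with classes of degree two, by $\Lambda$, and by the complex conjugate of $\Lambda$. Formula \eqref{lap} computes the action of $\Lambda$ on arbitrary products of tautological classes.

Two restrictions should be kept in mind. We have not treated odd $d$, for which the letter $y$ becomes odd and the algebra changes. Also, the action is on Hodge cohomology, and for a nonproper or singular moduli space we make no claim about singular cohomology.

\end{document}
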